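\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A\arabic{lemma}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\calP}{\mathcal P}
\newcommand{\calG}{\mathcal G}
\newcommand{\Lh}{\widehat L}
\newcommand{\kh}{\widehat k}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}

\title{Leave-one-out selection of the number of nearest neighbours}
\author{Claude}
\date{Autonomous unpublished manuscript}

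\begin{document}
\maketitle

\begin{abstract}
The number of neighbours in a nearest neighbour classifier is commonly chosen by minimizing the leave-one-out error. Existing distribution-free guarantees restrict the range of this search, and many depend on the dimension. We show that the leave-one-out error underestimates the true error by at most $n^{-1/3+o(1)}$, with high probability and simultaneously for all $k<n$, for every distribution and every dissimilarity measure. The selected classifier therefore satisfies an oracle inequality with leading constant one, and it is strongly universally consistent on $\R^d$. For each fixed $k$, the mean absolute error of the leave-one-out estimate is at most $n^{-1/3+o(1)}$, which improves the uniform rate $n^{-1/4}$ of Devroye and Wagner. An absolutely continuous example on the real line shows that the exponent $1/3$ is optimal for both estimation and selection.
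\end{abstract}

\noindent\textbf{Keywords:} cross-validation; deleted estimate; nearest neighbour classification; oracle inequality; universal consistency.

\section{Introduction}\label{sec:intro}

A nearest neighbour classifier needs nothing more than a way of comparing two observations. It applies equally to vectors, curves, strings and graphs, and predicts the label of a new object by a vote among the $k$ most similar objects in the sample \citep{fix,cover}. On $\R^d$ its expected error converges to the Bayes error for every distribution, provided that $k\to\infty$ and $k/n\to0$ \citep{stone}. These conditions leave a wide choice of $k$, and in practice the choice is often made by leave-one-out cross-validation. Each observation is classified by the others, and the value of $k$ producing the fewest mistakes is retained.

We study this procedure in its unmodified form. Write $L_k$ for the error probability of the $k$-neighbour rule trained on $n$ observations, $\Lh_k$ for its leave-one-out estimate, also called the deleted estimate, and $\kh$ for a minimizer of $\Lh_k$ over $1\le k<n$. How much worse than the best $k$ can $\kh$ be? To our knowledge, even universal consistency of the selected classifier has not been established when the whole range is searched.

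A classical example shows where the difficulty lies. Suppose that the labels are fair coin tosses and all observations rank their neighbours in the same order. If the first $k+1$ labels are evenly split, deleting any of them gives the majority to the opposite class. All these observations are then misclassified, although $L_k=1/2$. Such a tie is unlikely for a given large $k$, but with probability bounded away from zero it occurs for some $k\ge3n/4$. Thus $\max_k|\Lh_k-L_k|$ need not tend to zero, and the usual argument for model selection fails. In the example, however, the estimate errs by being too large. We prove that this is a general feature: gross underestimation is so unlikely that it can be excluded for all $k$ at once.

\subsection{The deleted estimate as a measure of risk}

Distribution-free analysis of the deleted estimate began with \citet{rogers}, who bounded its mean squared error by a multiple of $k/n$. For majority voting, \citet{dw} improved this to
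\begin{equation}\label{eq:dw}
\E(\Lh_k-L_k)^2\le C\sqrt k/n;
\end{equation}
see also \citet[Chapter~24]{dgl}. Inequality \eqref{eq:dw} gives a mean absolute error of order at most $n^{-1/4}$ for every $k$. The tie example shows that no better uniform exponent can be extracted from the second moment. Combined with a union bound, \eqref{eq:dw} justifies a search over $k=o(n^{2/3})$.

On $\R^d$, \citet{dw} also obtained an exponential inequality. Its exponent for a deviation $\varepsilon$ is of order $n\varepsilon^3/(k\gamma_d)$, where the geometric constant $\gamma_d$ grows exponentially with $d$. In fixed dimension this extends the permitted range to $k=o(n/\log n)$; selection over restricted ranges is discussed by \citet[Chapter~26]{dgl}. \citet{celisse} proved moment and exponential inequalities for leave-$p$-out estimates, again involving $\gamma_d$ and powers of $k$. \citet{bax} constructed a different validation procedure, with error bounds of order $\sqrt{(k+\log n)/n}$. None of these results controls a search that includes $k$ proportional to $n$.

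Two related lines of work concern different settings. In nearest neighbour regression with squared loss, the leave-one-out criterion is quadratic in the responses, and its minimizer has been analysed by \citet{li} and \citet{azadkia}. That structure is lost when the vote is thresholded. The general theory of stability \citep{kearns} does cover classification, but its nearly optimal high-probability bounds \citep{feldman,bkz} require uniform stability. A majority vote lacks this property, because one observation can reverse a prediction.

\subsection{Overview of the approach and main results}

Theorem~\ref{thm:uniform} gives an asymmetric bound on $\Lh_k-L_k$, valid for all $k$ simultaneously. Up to a factor $n^\gamma$ with $\gamma>0$ arbitrary, underestimation is at most $n^{-1/3}$ and overestimation is at most $n^{-1/3}+k/n$. The constants do not depend on the feature space. Oracle inequalities and strong consistency follow in Corollaries~\ref{cor:oracle} and~\ref{cor:consistency}. Theorem~\ref{thm:lower} shows that the exponent $1/3$ cannot be increased.

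The proof treats one class at a time. Once the observations of the other classes are fixed, an observation is correctly classified exactly when a certain set contains enough members of its own class. We prove a deviation inequality for all rules of this form, with arbitrary sets and thresholds (Theorem~\ref{thm:counting}). The sets are approximated by unions of cells of a small partition. Deleting an observation can only decrease the cell counts, which accounts for the asymmetry. For a suitable partition, the approximation matters only on a small part of the space. There we meet a smaller instance of the same problem, and iterating this reduction produces the exponent $1/3$.

\section{Nearest neighbour rules and the deleted estimate}\label{sec:framework}

\subsection{The classifier}

Let $(X,Y),(X_1,Y_1),(X_2,Y_2),\ldots$ be independent and identically distributed in $\calX\times\{1,\ldots,M\}$, where $M\ge2$ is fixed. Let $\rho:\calX\times\calX\to[0,\infty)$ be a dissimilarity. Given $x\in\calX$, order the first $n\ge2$ observations by increasing $\rho(x,X_i)$, resolving ties by the index $i$. For $1\le k<n$, let $g_k(x)$ be the most frequent label among the first $k$ observations in this order. A tied vote goes to the smallest of the tied labels. Dependence on $n$ is omitted from the notation.

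\subsection{The estimand}

The quantity to be estimated is the error probability of the fitted classifier,
\[
L_k:=\Pp\{g_k(X)\ne Y\mid (X_1,Y_1),\ldots,(X_n,Y_n)\}.
\]
Write $\mu$ for the law of $X$ and $p_c(x):=\Pp(Y=c\mid X=x)$. Every $L_k$ is at least the Bayes error $L^*:=1-\int\max_cp_c\,d\mu$.

\subsection{Deleted estimate and selection rule}

Let $g_k^{(-i)}$ be the classifier computed without observation $i$. Define
\[
\Lh_k:=\frac1n\sum_{i=1}^n\ind{g_k^{(-i)}(X_i)\ne Y_i},
\qquad
\kh\in\operatorname*{arg\,min}_{1\le k<n}\Lh_k.
\]
Any measurable choice of minimizer is allowed. The final classifier $g_{\kh}$ uses all $n$ observations.

\subsection{Assumptions}

The finite-sample results use only the first assumption below, which is in force throughout.

\begin{assumption}[Measurability]\label{ass:measurable}
The set $\calX$ is a measurable space and $\rho$ is jointly measurable.
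\end{assumption}

In particular, $\rho$ need not be symmetric or satisfy the triangle inequality. The second assumption ensures that some choice of $k$ approaches the Bayes error.

\begin{assumption}[Differentiation]\label{ass:differentiation}
The space $(\calX,\rho)$ is a separable metric space with its Borel sets. For every $c$ and $\mu$-almost every $x$, the $\mu$-average of $p_c$ over the closed ball of radius $r$ about $x$ tends to $p_c(x)$ as $r\downarrow0$.
\end{assumption}

By the Lebesgue--Besicovitch theorem, Assumption~\ref{ass:differentiation} holds for every distribution on Euclidean $\R^d$. Its role in general metric spaces is examined by \citet{cerou}.

\section{Estimation and selection theory}\label{sec:theory}

\subsection{Finite-sample uniform bound}

\begin{theorem}[Uniform bound for the deleted estimate]\label{thm:uniform}
For every $\gamma,A>0$ there is $C<\infty$, depending only on $\gamma$, $A$ and $M$, such that, with probability at least $1-Cn^{-A}$,
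\begin{equation}\label{eq:uniform}
-n^{-1/3+\gamma}\le\Lh_k-L_k\le n^\gamma\Bigl(n^{-1/3}+\frac kn\Bigr)
\qquad\text{for all }1\le k<n.
\end{equation}
\end{theorem}

The left inequality protects the selection rule, and it does not deteriorate as $k$ grows. The additional term on the right reflects the ties described in Section~\ref{sec:intro}. We record that example, whose version for a single $k$ is well known \citep{dgl,kearns}.

\begin{proposition}[Necessity of the asymmetry]\label{prop:ties}
Let $X$ be constant and let $Y$ be uniform on two labels. There is an absolute constant $c>0$ such that $\Pp\{\Lh_k-L_k\ge k/(2n)\}\ge c/\sqrt k$ for every odd $k<n$. Moreover,
\[
\liminf_{n\to\infty}\Pp\Bigl\{\max_{k<n}(\Lh_k-L_k)\ge\tfrac14\Bigr\}\ge\tfrac13.
\]
\end{proposition}

\subsection{Oracle inequalities and universal consistency}

\begin{corollary}[Oracle inequalities and mean absolute error]\label{cor:oracle}
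On the event \eqref{eq:uniform},
\begin{equation}\label{eq:oracle-path}
L_{\kh}\le\min_{k<n}\bigl(L_k+kn^{-1+\gamma}\bigr)+2n^{-1/3+\gamma}.
\end{equation}
For every $\gamma>0$ there is also $C<\infty$, depending only on $\gamma$ and $M$, such that
\begin{align}
\E L_{\kh}&\le\min_{k<n}\E L_k+Cn^{-1/3+\gamma},\label{eq:oracle-mean}\\
\max_{k<n}\E|\Lh_k-L_k|&\le Cn^{-1/3+\gamma}.\label{eq:mae}
\end{align}
\end{corollary}

The comparison in expectation carries no penalty for large $k$. Hence the expected excess risk of $g_{\kh}$ is asymptotically equivalent to $\min_k\E L_k-L^*$ whenever the latter is eventually at least $n^{-a}$ for some $a<1/3$. Since $A$ is arbitrary, the same conclusions hold for the joint selection of $k$ and of a dissimilarity from a deterministic list of polynomial size.

\begin{corollary}[Strong universal consistency]\label{cor:consistency}
Under Assumption~\ref{ass:differentiation}, $L_{\kh}\to L^*$ almost surely. In particular, this holds for every distribution on $\R^d\times\{1,\ldots,M\}$.
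\end{corollary}

One might expect a remainder close to $n^{-1/2}$ in these inequalities. The following theorem excludes this, even in one dimension and without distance ties.

\begin{theorem}[Matching lower bound]\label{thm:lower}
For every sufficiently large $n$ there are a two-class distribution on $\R$, with $\mu$ absolutely continuous, and a value $k<n$ such that
\[
\Pp\Bigl\{L_k-\Lh_k\ge\frac{n^{-1/3}}{25}\Bigr\}\ge\frac12,
\qquad
\E L_{\kh}-L^*\ge\frac{n^{-1/3}}{300},
\qquad
\E L_1-L^*\le n^{-4/3}.
\]
\end{theorem}

Taking suprema over all distributions on $\R^d$, for any $d\ge1$, we conclude that
\[
\sup\Bigl(\E L_{\kh}-\min_{k<n}\E L_k\Bigr)=n^{-1/3+o(1)},
\qquad
\sup\max_{k<n}\E|\Lh_k-L_k|=n^{-1/3+o(1)}.
\]
The same identities hold if the suprema also range over all feature spaces and dissimilarities.

\subsection{A deviation inequality for counting rules}

Let $\calZ$ be a measurable space. A \emph{counting rule} consists of a measurable set $R\subset\calZ\times\calZ$, with sections $R_z:=\{z':(z,z')\in R\}$, and a measurable threshold $h:\calZ\to\R$. A finite point configuration $\eta$, viewed as a counting measure, \emph{covers} $z$ if $\eta(R_z)\ge h(z)$. When $\eta$ is a Poisson process with finite intensity measure $\lambda$, set
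\begin{equation}\label{eq:D}
D:=\int\ind{(\eta-\delta_z)(R_z)\ge h(z)}\,\eta(dz)-\int\ind{\eta(R_z)\ge h(z)}\,\lambda(dz).
\end{equation}
The first term counts the points covered by the remaining points, and the second is the mass of the covered region. For $R_z=\{z\}$ and $h=1$ on a countable space, this comparison underlies the missing-mass estimator of \citet{good}.

\begin{theorem}[Deviation of the deleted coverage]\label{thm:counting}
For every $\gamma,A>0$ there is $C<\infty$, depending only on $\gamma$ and $A$, with the following property. Let $n\ge2$ and $K\ge0$ be real numbers such that $\lambda(\calZ)\le n$ and $\lambda(R_z)\le K$ for all $z$. Then
\[
\Pp\bigl\{-n^\gamma(n^{2/3}+K)\le D\le n^{2/3+\gamma}\bigr\}\ge1-Cn^{-A}.
\]
\end{theorem}

The choice $K=n$ is always available, so the upper bound on $D$ holds for every counting rule. The family $(R_z)$ may have infinite Vapnik--Chervonenkis dimension.

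The proof, in Appendix~\ref{app:counting}, draws on three earlier ideas. Splitting a sample into blocks and reducing its size recursively is used by \citet{feldman} for uniformly stable algorithms. Perturbing a fraction $1/b$ of the votes changes a majority with probability of order at most $b^{-1/2}$, which is the noise stability studied by \citet{peres}. Partitions generated by a few random neighbourhoods appear in proofs of regularity lemmas \citep{ishigami}. Here such a partition isolates the simultaneous near-ties that prevent noise stability from holding with high probability.

\begin{remark}[Monotonicity alone is insufficient]\label{rem:weights}
Theorem~\ref{thm:counting} fails if $\eta(R_z)$ is replaced by $\int w(z,z')\,\eta(dz')$ for a general bounded $w\ge0$. Let $n$ be even and let $\lambda$ be uniform on the circle with mass $n$. Put
\[
\varepsilon=n^{-4},\qquad w(z,z')=\{1-\varepsilon-\cos(z-z')\}_+,\qquad h=n(1-\varepsilon)+\varepsilon/2.
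\]
Suppose that $\eta$ has exactly $n$ points $Z_j$ and that $|\sum_je^{iZ_j}|<\varepsilon/2$. Then $\sum_j\{1-\varepsilon-\cos(z-Z_j)\}$ lies in $(h-\varepsilon,h)$ for all $z$. At $z=Z_j$, deleting the $j$th term adds $\varepsilon$, so every sample point is covered by the others. The covered region is contained in $n$ arcs of length $O(\sqrt\varepsilon)$, and hence $D\ge n-O(1)$. Given $n$ points, $\sum_je^{iZ_j}$ is distributed as the difference of two independent sums of $n/2$ terms. By Cauchy--Schwarz, these sums fall in the same square of a grid of mesh $\varepsilon/4$ with probability at least $c\varepsilon^2/n^2$. Thus $D\ge n-O(1)$ with probability at least $cn^{-11}$.
\end{remark}

\section{Discussion}\label{sec:discussion}

The deleted estimate is not uniformly accurate over the nearest neighbour family, yet it can be minimized over the entire family. Its large errors cause some values of $k$ to be overlooked, while a poor value cannot appear much better than it is. Neither fact depends on the geometry of the feature space.

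The lower bound explains the exponent. A group of $k+1$ observations voting on one another is tied with probability of order $k^{-1/2}$, and a tie makes all of them wrong. Because the deleted estimate is nearly unbiased, it compensates by underestimating the error by about $k^{-1/2}$ when there is no tie. With about $n/k$ groups, all ties can be avoided with constant probability once $k$ is of order $n^{2/3}$. The underestimation is then of order $n^{-1/3}$.

Some questions remain. We determine the exponent but not the subpolynomial factor, and the constants in our proof grow rapidly as $\gamma\downarrow0$. Under a margin condition, a version of Theorem~\ref{thm:counting} that scales with the mass of the disagreement region could give a smaller remainder. Finally, Remark~\ref{rem:weights} shows that an extension to weighted votes would have to use more about the weights than their sign.

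\appendix

\section{Proofs for Section~\ref{sec:theory}}\label{app:proofs}

We call a probability, or the corresponding event, \emph{negligible} if it is at most $C_An^{-A}$ for every $A>0$. The constants $C_A$ may depend on fixed numerical parameters, such as $\gamma$ and $M$, but never on the space, the measure or the rule. A union of polynomially many such events is negligible, and bounded values of $n$ may be ignored.

We write $\nu(f)=\int f\,d\nu$ and count the points of a configuration with multiplicity. For a Poisson process $\xi$ with finite intensity $\nu$ and a bounded measurable $u$, define
\[
\Delta(u):=\int u(z,\xi-\delta_z)\,\xi(dz)-\int u(z,\xi)\,\nu(dz).
\]
The Mecke equation \citep[Chapter~4]{last} states that $\E\Delta(u)=0$. We also use the following tail bound. If $|f|\le1$, $\sigma\ge1$ and $\nu(f^2)\le\sigma^2$, then
\begin{equation}\label{eq:tail}
\Pp\{|\xi(f)-\nu(f)|>t\sigma\}\le2e^{1-t},\qquad t>0.
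\end{equation}
Indeed, for $\theta=\pm1/\sigma$ we have $\log\E e^{\theta\{\xi(f)-\nu(f)\}}=\nu(e^{\theta f}-1-\theta f)\le\theta^2\nu(f^2)\le1$.

\subsection{Auxiliary lemmas}

\begin{lemma}[Sparse dependence]\label{lem:sparse}
Suppose that $\nu(\calZ)\le m$, where $m\ge1$. Let $S\subset\calZ\times\calZ$ be measurable with $\nu(S_z)\le1$ for all $z$. Suppose that $0\le u\le1$ and that $u(z,\xi)$ depends on $\xi$ only through its restriction to $S_z$. Then, for every integer $\ell\ge1$,
\[
\E\Delta(u)^{2\ell}\le C_\ell m^\ell,
\]
where $C_\ell$ depends only on $\ell$.
\end{lemma}

\begin{proof}
Put $N=\lceil m\rceil$. Write $\xi=\xi_1+\cdots+\xi_N$ with independent Poisson summands of intensity $\nu/N$, and take further independent copies $\xi_1',\ldots,\xi_N'$. Let $\omega_i=(\xi_i,\xi_i')$, and let $V_i$ be the number of points of $\xi_i+\xi_i'$. This is a Poisson variable with mean at most two. For $T\subset\{1,\ldots,N\}$, put $\xi^{T,i}=\xi-\sum_{j\in T\setminus\{i\}}\xi_j$ and
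\[
G_i^T:=\int u(z,\xi^{T,i}-\delta_z)\,\xi_i(dz)-\int u(z,\xi^{T,i})\,\xi_i'(dz).
\]
Then $|G_i^T|\le V_i$, and the Mecke equation gives $\E[G_i^T\mid\omega_j,\ j\ne i]=0$. Since $\Delta(u)$ is the conditional expectation of $\sum_iG_i^\varnothing$ given $\xi_1,\ldots,\xi_N$, Jensen's inequality yields
\begin{equation}\label{eq:expansion}
\E\Delta(u)^{2\ell}\le\sum_{i_1,\ldots,i_{2\ell}}\E\prod_{a=1}^{2\ell}G_{i_a}^\varnothing.
\end{equation}

Fix a tuple. Let $I$ be its set of indices and let $J\subset I$ consist of those that occur exactly once. For $T\subset J$, write $\Pi^T=\prod_aG_{i_a}^T$. If $j\in T$, the only factor depending on $\omega_j$ is $G_j^T$, so $\E\Pi^T=0$. Consequently,
\begin{equation}\label{eq:alternating}
\E\Pi^\varnothing=\E\sum_{T\subset J}(-1)^{|T|}\Pi^T.
\end{equation}
For $i\ne j$, write $i\to j$ if $\xi_j(S_z)>0$ for some point $z$ of $\xi_i+\xi_i'$. Suppose that some $j\in J$ receives no arrow from $I\setminus\{j\}$. Then $\Pi^{T\cup\{j\}}=\Pi^T$ for all $T$, and the sum in \eqref{eq:alternating} vanishes. It follows that
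\[
|\E\Pi^\varnothing|\le2^{|J|}\sum_\pi\E\Bigl[\prod_aV_{i_a}\prod_{j\in J}\ind{\pi(j)\to j}\Bigr],
\]
where $\pi$ runs over the maps $J\to I$ without fixed points.

In the directed graph with edges $(\pi(j),j)$, every vertex has at most one incoming edge. Its cycles are therefore disjoint, and each has at least two edges. Dropping one indicator from each cycle leaves a directed forest with at least $|J|/2$ edges. For $i\ne j$ and any integer $r\ge0$, the Mecke equation gives
\[
\E[V_j^r\ind{i\to j}\mid\omega_i]
\le\int\E[V_j^r\xi_j(S_z)]\,(\xi_i+\xi_i')(dz)
\le\frac{V_i}N\,\E(V_j+1)^r.
\]
Integrate the variables of the forest successively, starting from the leaves. Each edge contributes a factor $C_\ell/N$ and raises the power of its parent's $V_i$ by one. All powers stay below $4\ell+1$, so $|\E\Pi^\varnothing|\le C_\ell N^{-|J|/2}$.

A tuple with $|J|=s$ has at most $\ell+s/2$ distinct indices. There are at most $C_\ell N^{\ell+s/2}$ such tuples, and substitution in \eqref{eq:expansion} completes the proof.
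\end{proof}

\begin{lemma}[Conditional anti-concentration]\label{lem:anti}
Let $\eta$ be a Poisson process with finite intensity $\lambda$. Let $\calP$ be a finite measurable partition, let $\calG=\sigma(\eta(P):P\in\calP)$, and let $S$ be a measurable set with
\[
v:=\sum_{P\in\calP}\min\{\lambda(P\cap S),\lambda(P\setminus S)\}\ge1.
\]
Outside a $\calG$-measurable event of probability at most $2e^{1-\sqrt v/4}$,
\[
\sup_j\Pp\{\eta(S)=j\mid\calG\}\le2/\sqrt v.
\]
\end{lemma}

\begin{proof}
A sum $T$ of independent Bernoulli variables with total variance $\Sigma^2>0$ satisfies $|\E e^{i\theta T}|\le\exp\{-2\Sigma^2\sin^2(\theta/2)\}$. Fourier inversion gives
\begin{equation}\label{eq:bernoulli}
\sup_j\Pp(T=j)\le\frac1{2\pi}\int_\R e^{-2\Sigma^2\theta^2/\pi^2}\,d\theta\le\frac1\Sigma.
\end{equation}
Discard the null cells and put $a_P=\lambda(P\cap S)/\lambda(P)$. Given $\calG$, the variable $\eta(S)$ is a sum of independent Bernoulli variables with variance $\eta(f)$, where $f=\sum_Pa_P(1-a_P)\mathbf 1_P$. We have $\lambda(f)\ge v/2$ and $\lambda(f^2)\le\lambda(f)\le v$. By \eqref{eq:tail}, $\Pp\{\eta(f)<v/4\}\le2e^{1-\sqrt v/4}$. Apply \eqref{eq:bernoulli} on the complementary event.
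\end{proof}

\subsection{Proof of Theorem~\ref{thm:counting}}\label{app:counting}

Call $\alpha\in[2/3,1]$ \emph{admissible} if, for every $\gamma>0$, the inequalities
\[
-n^\gamma(n^\alpha+K)\le D\le n^{\alpha+\gamma}
\]
hold outside a negligible event, uniformly under the hypotheses of the theorem. Since $-n\le D\le\eta(\calZ)$, the value $1$ is admissible. We shall prove that, if $\alpha$ is admissible, then so is
\begin{equation}\label{eq:recursion}
\alpha':=1-\frac\beta2,\qquad\text{where }\beta:=\frac\alpha{3\alpha-1}\in\Bigl[\frac12,\frac23\Bigr].
\end{equation}
We have $\alpha'-2/3=(\alpha-2/3)/(6\alpha-2)$, so each application at least halves the distance to $2/3$. For a given $\gamma$, finitely many applications therefore prove the theorem.

\medskip\noindent\emph{Step 1: reduction to one block.}

We may assume $\lambda(\calZ)=n$. To arrange this, add an atom that belongs to no $R_z$ and has an empty section and threshold one; this does not change $D$. Fix $\gamma\in(0,1/12)$ and set
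\[
t=n^\gamma,\quad m=n^\beta,\quad b=\lceil n^{1-\beta}\rceil,\quad
\tau=\frac{t^2}{\sqrt b},\quad n_1=2t^2n^{(3\beta-1)/2}.
\]
Using $\alpha(3\beta-1)=\beta$, we obtain, for large $n$,
\begin{equation}\label{eq:parameters}
\frac1n\le\tau\le1,\qquad
\frac{\tau n+1}b\le n_1,\qquad
n^{1/4}\le n_1\le n,\qquad
n_1^{\alpha+\gamma}\le2t^3\sqrt m.
\end{equation}

Split $\eta$ into $b$ independent Poisson processes of intensity $\nu=\lambda/b$, so that $\nu(\calZ)\le m$. Let $\xi$ be the first block and put $\zeta=\eta-\xi$. For a measurable $\calY\subset\calZ$, define
\[
D_1[\calY]:=\int_\calY\ind{(\eta-\delta_z)(R_z)\ge h(z)}\,\xi(dz)
-\int_\calY\ind{\eta(R_z)\ge h(z)}\,\nu(dz).
\]
The variable $D$ is a sum of $b$ variables distributed as $D_1[\calZ]$. Let $F$ be the event that
\begin{equation}\label{eq:block}
-6t^3\sqrt m-2tK/b\le D_1[\calZ]\le6t^3\sqrt m
\end{equation}
fails. Since $b\sqrt m\le2n^{\alpha'}$ and $\gamma$ is arbitrarily small, it suffices to show that $F$ is negligible.

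\medskip\noindent\emph{Step 2: approximation on a fixed partition.}

Fix an integer $q\ge1$ and a deterministic partition $\calP$ with at most $2^q$ cells. Constants in negligible probabilities may now depend on $q$. Let $Q_z$ be the union of the cells $P$ with $\lambda(P\cap R_z)>\lambda(P\setminus R_z)$, and put
\[
f_z:=\mathbf 1_{R_z}-\mathbf 1_{Q_z},\qquad
\sigma(z)^2:=\nu(f_z^2)=\frac1b\sum_{P\in\calP}\min\{\lambda(P\cap R_z),\lambda(P\setminus R_z)\}.
\]
Define the random set of near-ties
\[
B(\calP):=\{z:\sigma(z)>1,\ |\eta(R_z)-h(z)|\le2t\sigma(z)\}.
\]
Steps 2--4 establish that, uniformly in $\calP$,
\begin{equation}\label{eq:claim}
F\cap\{\lambda(B(\calP))\le\tau n\}\quad\text{is negligible}.
\end{equation}

Say that $z$ is \emph{atypical} for a configuration $\chi$ if $\sigma(z)>1$ and $|\chi(f_z)-\nu(f_z)|>t\sigma(z)$. By \eqref{eq:tail}, a fixed $z$ is atypical for $\xi$ with probability at most $2e^{1-t}$. The Mecke equation and Markov's inequality show that, outside a negligible event,
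\begin{equation}\label{eq:typical}
\begin{gathered}
\text{no point $z$ of $\xi$ is atypical for $\xi-\delta_z$},\\
\lambda\{z:z\text{ is atypical for }\xi\}\le1.
\end{gathered}
\end{equation}

For a deterministic vector $s\in\{0,\ldots,\lfloor2n\rfloor\}^\calP$, set
\[
h^s(z):=h(z)-\zeta(R_z)-\sum_{P\subset Q_z}s_P,
\qquad
u^s(z,\chi):=\ind{\chi(f_z)\ge h^s(z)}.
\]
Divide $\calZ$ into the three sets
\begin{align*}
\calZ_0&:=\{z:\sigma(z)\le1\},\\
\calZ_1^s&:=\{z:\sigma(z)>1,\ |\nu(f_z)-h^s(z)|>t\sigma(z)\},\\
\calZ_2^s&:=\{z:\sigma(z)>1,\ |\nu(f_z)-h^s(z)|\le t\sigma(z)\}.
\end{align*}
These sets and the function $u^s$ depend on $\zeta$ and $s$, but not on $\xi$.

\medskip\noindent\emph{Step 3: estimates on the three sets.}

Condition on $\zeta$ and fix $s$. Each estimate in this step holds outside a negligible event.

For $z\in\calZ_0$, the value $u^s(z,\xi)$ depends only on the points in $R_z\mathbin\triangle Q_z$, a set of $\nu$-measure at most one. Apply Lemma~\ref{lem:sparse}, taking $S_z$ empty for $z\notin\calZ_0$. Markov's inequality with arbitrarily large $\ell$ gives
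\begin{equation}\label{eq:part0}
|\Delta(\mathbf 1_{\calZ_0}u^s)|\le t\sqrt m.
\end{equation}

If $z\in\calZ_1^s$ is not atypical for $\chi$, then $u^s(z,\chi)=\ind{\nu(f_z)\ge h^s(z)}$. Let $w(z)$ equal the latter indicator on $\calZ_1^s$ and zero elsewhere. From \eqref{eq:typical} and \eqref{eq:tail},
\begin{equation}\label{eq:part1}
|\Delta(\mathbf 1_{\calZ_1^s}u^s)|\le|\xi(w)-\nu(w)|+1\le t\sqrt m+1.
\end{equation}

On $\calY=\calZ_2^s$ we keep the original rule. Condition also on the restriction of $\xi$ to the complement of $\calY$. Then $D_1[\calY]$ is exactly the statistic \eqref{eq:D} for the Poisson process $\xi|_\calY$, with sections $R_z\cap\calY$ and threshold
\[
h(z)-\zeta(R_z)-\xi(R_z\setminus\calY).
\]
These sections have $\nu$-measure at most $K/b$. We apply the admissibility of $\alpha$ with $n_1$ in place of $n$. Since $n_1\ge n^{1/4}$, the exceptional probability is negligible in $n$. By \eqref{eq:parameters},
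\begin{equation}\label{eq:part2}
\nu(\calZ_2^s)\le n_1
\quad\Longrightarrow\quad
-2t^3\sqrt m-tK/b\le D_1[\calZ_2^s]\le2t^3\sqrt m.
\end{equation}

There are at most $(2n+1)^{2^q}$ vectors $s$. Hence \eqref{eq:part0}--\eqref{eq:part2} hold for all of them simultaneously, outside a negligible event.

\medskip\noindent\emph{Step 4: substitution of the observed cell counts.}

The event $\xi(\calZ)>2n$ is negligible, so we may now take $s_P=\xi(P)$. With this choice,
\begin{align}
\eta(R_z)-h(z)&=\xi(f_z)-h^s(z),\label{eq:identity1}\\
(\eta-\delta_z)(R_z)-h(z)&=(\xi-\delta_z)(f_z)-h^s(z)-\ind{z\in Q_z}.\label{eq:identity2}
\end{align}
The last term in \eqref{eq:identity2} can only turn a covered point into an uncovered one. Every cell contained in some $Q_z$ has $\lambda$-measure at most $2K$. Let $Q^*$ be the union of all cells with $\lambda(P)\le2K$, and write $\calY=\calZ_0\cup\calZ_1^s$. The two identities imply
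\begin{equation}\label{eq:sandwich}
\Delta(\mathbf 1_\calY u^s)-\xi(Q^*)\le D_1[\calY]\le\Delta(\mathbf 1_\calY u^s).
\end{equation}
For large $n$ we have $\nu(Q^*)\le2^{q+1}K/b\le tK/b$. By \eqref{eq:tail}, $\xi(Q^*)\le tK/b+t\sqrt m$ outside a negligible event.

By \eqref{eq:identity1}, every element of $\calZ_2^s$ either belongs to $B(\calP)$ or is atypical for $\xi$. If $\lambda(B(\calP))\le\tau n$, then \eqref{eq:typical} and \eqref{eq:parameters} give $\nu(\calZ_2^s)\le(\tau n+1)/b\le n_1$. Thus \eqref{eq:part2} applies. Together with \eqref{eq:part0}, \eqref{eq:part1} and \eqref{eq:sandwich}, it yields \eqref{eq:block}. This proves \eqref{eq:claim}.

\medskip\noindent\emph{Step 5: random refinement of the partition.}

Let $W_1,\ldots,W_q$ be independent with law $\lambda/n$, and independent of all blocks. Let $\calP_r$ be the partition generated by $R_{W_1},\ldots,R_{W_r}$, with $\calP_0$ trivial. Define
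\[
H_r:=\{W_j\in B(\calP_{j-1})\text{ for all }1\le j\le r\},
\]
so that $H_0$ is the sure event. We bound $\Pp(H_q)$ in two ways, writing $\varepsilon_n$ for a common negligible bound on the exceptional probabilities.

First, apply \eqref{eq:claim} conditionally on $W_1,\ldots,W_{r-1}$. Integrating over $W_r$ gives
\[
\Pp(F\cap H_r)=\E\Bigl[\mathbf 1_{F\cap H_{r-1}}\frac{\lambda(B(\calP_{r-1}))}n\Bigr]
\ge\tau\,\Pp(F\cap H_{r-1})-\varepsilon_n.
\]
Therefore
\begin{equation}\label{eq:Hlower}
\Pp(H_q)\ge\tau^q\,\Pp(F)-q\varepsilon_n.
\end{equation}

Second, condition on $W_1,\ldots,W_q$. The event $H_{r-1}$ is then determined by the counts $\eta(P)$, $P\in\calP_{r-1}$. Let $\sigma=\sigma(W_r)$ be computed for the partition $\calP_{r-1}$. If $\sigma\le1$, the event $H_r$ is empty. Otherwise it requires $\eta(R_{W_r})$ to take one of at most $4t\sigma+1\le5t\sigma$ specified values. Lemma~\ref{lem:anti} applies with $v=b\sigma^2\ge n^{1/3}$ and gives
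\[
\Pp(H_r)\le\frac{10t}{\sqrt b}\,\Pp(H_{r-1})+\varepsilon_n
=\frac{10\tau}t\,\Pp(H_{r-1})+\varepsilon_n.
\]
For large $n$ it follows that $\Pp(H_q)\le(10\tau/t)^q+q\varepsilon_n$. Comparing with \eqref{eq:Hlower} and using $\tau\ge1/n$, we obtain
\[
\Pp(F)\le10^qn^{-\gamma q}+2qn^q\varepsilon_n.
\]
For each fixed $q$ the last term is negligible. The event $F$ does not depend on $q$, so choosing $q\ge A/\gamma$ shows that $\Pp(F)\le C_An^{-A}$. This proves the admissibility of $\alpha'$ in \eqref{eq:recursion}, and hence the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:uniform}}

Attach independent uniform marks $U_i\in[0,1]$ to the observations, and resolve distance ties by increasing mark. Sorting the observations by their marks leaves an independent and identically distributed sample. The joint law of $(g_k,L_k,\Lh_k)_{k<n}$ is therefore unchanged, and the classifier now depends only on the unordered marked sample.

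For two classes and odd $k$, the next lemma is the familiar description of a majority vote through classwise neighbour distances; compare \citet{patrick}.

\begin{lemma}[Reduction to a counting rule]\label{lem:reduction}
Fix $k$, a class $c$, and $n'$ marked observations from the other classes. There is a counting rule on $\calZ=\calX\times[0,1]$, with $1\le h\le k$, having the following property. Whenever a configuration $\chi$ of class-$c$ observations is added, with all marks distinct and at least $k$ observations in total,
\[
g_k(x)=c\quad\Longleftrightarrow\quad\chi(R_z)\ge h(z),\qquad z=(x,u)\in\calZ.
\]
\end{lemma}

\begin{proof}
Order the fixed observations from $x$ as $o_1,\ldots,o_{n'}$. If exactly $j$ of the $k$ nearest neighbours have class $c$, the others are $o_1,\ldots,o_{k-j}$. Whether $c$ wins is thus determined by $j$. Increasing $j$ adds a vote for $c$ and removes a vote from another class, so it preserves a win. Also, $c$ wins for $j=k$ and cannot win for $j=0$. Let $h(z)$ be the smallest winning $j$ in $\{\max(1,k-n'),\ldots,k\}$.

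At least $h(z)$ of the $k$ nearest neighbours have class $c$ exactly when at least $h(z)$ class-$c$ observations precede $o_{k-h(z)+1}$. Let $R_z$ be the set of marked points preceding that observation in the order from $x$. If $k-h(z)+1>n'$, let $R_z=\calZ$. These definitions involve finitely many comparisons of measurable functions, so $R$ and $h$ are measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Replace the sample by a Poisson process whose intensity is $n$ times the law of $(X,U,Y)$. Its class-$c$ parts $\eta_c$ are independent Poisson processes on $\calZ$, with intensities $\lambda_c$ of mass at most $n$. Fix $k$ and $c$, and condition on the other classes. Let $D_c$ be the statistic \eqref{eq:D} for $\eta_c$ and the rule of Lemma~\ref{lem:reduction}.

Put $K=2k+n^{2/3}$ and $\calY=\{z:\lambda_c(R_z)>K\}$. For $z\in\calY$, the threshold is less than half of $\lambda_c(R_z)$. By \eqref{eq:tail}, $z$ is uncovered with probability at most $2\exp(1-n^{1/3}/2)$. The Mecke equation and Markov's inequality then give two conclusions outside a negligible event: every point of $\eta_c$ in $\calY$ is covered by the other points, and the uncovered part of $\calY$ has $\lambda_c$-measure at most one. Replacing $(R_z,h(z))$ by $(\varnothing,0)$ on $\calY$ therefore changes $D_c$ by at most one. Theorem~\ref{thm:counting}, applied to the modified rule, yields
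\[
-2n^\gamma(n^{2/3}+k)-1\le D_c\le n^{2/3+\gamma}+1
\]
outside a negligible event. A union bound makes this simultaneous in $c$ and $k<n$.

The Poisson process has exactly $n$ points with probability at least $1/(e\sqrt n)$. Conditioning on this event preserves negligibility and recovers the original sample. By Lemma~\ref{lem:reduction}, on this event,
\[
\sum_{c=1}^MD_c=n(1-\Lh_k)-n(1-L_k)=n(L_k-\Lh_k).
\]
Sum the bounds over $c$, using $\gamma/2$ in place of $\gamma$. For large $n$ the constant factors are absorbed by $n^{\gamma/2}$, which proves \eqref{eq:uniform}.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor:oracle} and~\ref{cor:consistency}}

Both proofs use a standard property of order statistics. Fix $x$, and condition on the distance $r$ and mark $u$ of its $(k+1)$st neighbour. In random order, the $k$ nearest observations are independent, with the law of $(X,U,Y)$ conditioned on
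\begin{equation}\label{eq:ball}
\{\rho(x,X)<r\}\cup\{\rho(x,X)=r,\ U<u\}.
\end{equation}
In particular, their class counts $N_1,\ldots,N_M$ are conditionally multinomial.

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
Let $O=\max_{k<n}(L_k-\Lh_k)_+$. For every $k$,
\begin{equation}\label{eq:basic}
L_{\kh}\le\Lh_{\kh}+O\le\Lh_k+O.
\end{equation}
Together with \eqref{eq:uniform}, this proves \eqref{eq:oracle-path}. Theorem~\ref{thm:uniform} with $A=1$ also gives $\E O\le Cn^{-1/3+\gamma}$.

We bound the bias by the stability argument of \citet{dw}. Delete a uniformly chosen observation from the marked sample. The prediction at $x$ can change only if that observation is among the $k$ nearest and the two largest class counts differ by at most two. Given the sample, the first event has probability $k/n$. The second requires $|N_c-N_{c'}|\le2$ and $N_c+N_{c'}\ge k/M$ for some $c\ne c'$.

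Conditionally on $(r,u)$ and on $N_c+N_{c'}=\ell$, the count $N_c$ is binomial with $\ell$ trials. At most three integers $j$ satisfy $|2j-\ell|\le2$, and the probability of each is largest when the success probability equals $j/\ell$. For $\ell\ge4$ this ratio lies in $[1/4,3/4]$, so \eqref{eq:bernoulli} bounds their total probability by $7/\sqrt\ell$. The same bound is trivial for $1\le\ell<4$. Summing over pairs of classes and integrating over $x$, we obtain
\[
|\E\Lh_k-\E L_k|\le\frac kn\binom M2\frac{7\sqrt M}{\sqrt k}\le\frac{4M^{5/2}}{\sqrt n}.
\]
Here we used that $\E\Lh_k$ is the expected error of the rule trained on $n-1$ observations. Taking expectations in \eqref{eq:basic} proves \eqref{eq:oracle-mean}. Finally, \eqref{eq:mae} follows from $\E|\Lh_k-L_k|\le\E(\Lh_k-L_k)+2\E O$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consistency}]
Put $k_n=\lfloor\sqrt n\rfloor$. Apply \eqref{eq:oracle-path} with $\gamma=1/6$ and $A=2$. The Borel--Cantelli lemma gives $L^*\le L_{\kh}\le L_{k_n}+o(1)$ almost surely. It remains to show that $L_{k_n}\to L^*$ almost surely. This is classical \citep{devroye81,chaudhuri}, and we include the argument to cover our conventions for ties.

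Fix $x$ in the support of $\mu$ at which Assumption~\ref{ass:differentiation} holds for all $c$; almost every $x$ qualifies. The averages of $p_c$ over open balls also converge to $p_c(x)$, since an open ball is an increasing union of closed balls. The law of $(X,Y)$ conditioned on \eqref{eq:ball} is a mixture of its laws conditioned on the open and closed balls. Its class probabilities are therefore within any prescribed $\varepsilon>0$ of $p_c(x)$ whenever $r$ is sufficiently small.

For each $r_0>0$, the probability that $r>r_0$ decreases exponentially in $n$, because $k_n/n\to0$. By Hoeffding's inequality, some vote share differs from its conditional mean by more than $\varepsilon$ with probability at most $2Me^{-2k_n\varepsilon^2}$. Both bounds are summable in $n$. Thus, almost surely, $g_{k_n}(x)$ eventually maximizes $c\mapsto p_c(x)$. Fubini's theorem and dominated convergence give $L_{k_n}\to L^*$ almost surely.
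\end{proof}

\subsection{Proof of Proposition~\ref{prop:ties} and Theorem~\ref{thm:lower}}

In this subsection the two labels are written as $\pm1$.

\begin{proof}[Proof of Proposition~\ref{prop:ties}]
Here $L_k=1/2$ for every $k$. If $k$ is odd and $Y_1+\cdots+Y_{k+1}=0$, each of the first $k+1$ observations is misclassified when deleted. This event has probability at least a constant multiple of $k^{-1/2}$. Given the first $k+1$ labels, at least half of the remaining observations are misclassified with probability at least $1/2$. This proves the first assertion.

If the partial sums of the labels vanish at some time $k+1\in[3n/4,n]$, then $\Lh_k\ge3/4$. By the arcsine law for the last zero of simple random walk \citep[Chapter~III]{feller}, the probability of this event tends to $1-(2/\pi)\arcsin\sqrt{3/4}=1/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Set
\[
k=2\lfloor n^{2/3}/2\rfloor-1,\qquad
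b=\lfloor n^{1/3}/4\rfloor,\qquad
a=\Bigl\lfloor\frac{n^{2/3}}{100\log n}\Bigr\rfloor,\qquad
\theta=\frac{2a\log n}n.
\]
Thus $k$ is odd, $\theta\le n^{-1/3}/50$ and $\theta\sim n^{-1/3}/50$.

\medskip\noindent\emph{Step 1: construction of the distribution.}

Consider the intervals $I_j=[4^j,4^j+1]$ for $1\le j\le a+b$. Each of the first $b$ is a \emph{noise interval} of mass $(1-\theta)/b$. On it, $X=4^j+2^{-n^3V}$ with $V$ uniform on $[0,1]$, and $Y$ is an independent fair sign. Each remaining interval is a \emph{signal interval}. Its first and last quarters each carry uniform mass $(\log n)/n$, with labels $+1$ and $-1$ respectively.

The law of $X$ is absolutely continuous, and $L^*=(1-\theta)/2$. The one-neighbour rule is correct on every signal quarter that contains an observation. A given quarter is empty with probability at most $1/n$, so $\E L_1-L^*\le\theta/n\le n^{-4/3}$.

\medskip\noindent\emph{Step 2: the design and the true errors.}

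Put $k_0=\lfloor\log^2n\rfloor$. Binomial tail bounds and a union bound show that the following properties hold with probability tending to one:
\begin{enumerate}[label=(\roman*)]
\item every noise interval contains at least $k+1$ observations;
\item the values of $V$ differ pairwise by more than $n^{-3}$;
\item every signal interval contains at most $k_0$ observations;
\item the signal intervals contain at most $2\theta n$ observations in total.
\end{enumerate}
Condition on a design $X_1,\ldots,X_n$ with these properties. The labels in the noise intervals remain independent fair signs.

From any $x\in I_j$, the observations in $I_j$ come first. They are followed by those to the left, in decreasing order, and then by those to the right, in increasing order. By (iii), $g_\ell$ is constant on each signal interval whenever $\ell\ge k_0$. Hence
\begin{equation}\label{eq:true}
L_\ell=\frac12=L^*+\frac\theta2\qquad\text{for all }k_0\le\ell<n.
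\end{equation}

\medskip\noindent\emph{Step 3: the deleted estimate for few neighbours.}

Let $T_\ell$ be the sum of $Y_ig_\ell^{(-i)}(X_i)$ over the observations in noise intervals. By (iv),
\begin{equation}\label{eq:T}
\Bigl|n\Lh_\ell-\frac{n-T_\ell}2\Bigr|\le\theta n\le\frac{n^{2/3}}{50}.
\end{equation}
Two distinct summands of $T_\ell$ are orthogonal unless each observation is among the $\ell$ neighbours of the other. Indeed, otherwise one of the two labels appears in their product only as a linear factor. Thus $\E T_\ell^2\le n(\ell+1)$. Chebyshev's inequality gives $\max_{\ell\le k_0}T_\ell\le n^{3/5}$ with probability tending to one.

\medskip\noindent\emph{Step 4: the deleted estimate for $k$ neighbours.}

Call the leftmost $k+1$ observations of a noise interval its \emph{core}. By (ii), distinct offsets from $4^j$ differ by a factor greater than two. Within $I_j$, an observation is therefore closer to all observations on its left than to any on its right. It follows that the $k$ neighbours of a core observation are the other members of its core. The neighbours of every other noise observation lie to its left. The summands of $T_k$ outside the cores are thus orthogonal, and their sum is at least $-n^{3/5}$ with probability tending to one.

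Let $S_j$ be the sum of the labels in the $j$th core. If $S_j\ne0$, then $|S_j|\ge2$, deleting a label does not change the majority, and the core contributes $|S_j|$ to $T_k$. Since $\Pp(S_j=0)\le(k+1)^{-1/2}$, all $S_j$ are nonzero with probability at least $1-b/\sqrt{k+1}=3/4-o(1)$. H\"older's inequality gives
\[
\E|S_j|\ge\frac{(\E S_j^2)^{3/2}}{(\E S_j^4)^{1/2}}\ge\sqrt{\frac{k+1}3},
\]
and the variance of $\sum_j|S_j|$ is at most $b(k+1)\le n$. As $1/(4\sqrt3)>1/8$, we conclude that $T_k\ge n^{2/3}/8$ with probability at least $3/4-o(1)$.

\medskip\noindent\emph{Step 5: comparison of the candidates.}

Combine Steps 3 and 4 with \eqref{eq:T}. For large $n$, with unconditional probability at least $1/2$, relation \eqref{eq:true} holds and
\[
\Lh_k\le\frac12-\frac{n^{-1/3}}{25}
<\frac12-\frac{n^{-1/3}}{50}-\frac{n^{-2/5}}2
\le\min_{\ell\le k_0}\Lh_\ell.
\]
On this event $L_k-\Lh_k\ge n^{-1/3}/25$. Also $\kh>k_0$, so $L_{\kh}-L^*=\theta/2$. Since $L_{\kh}\ge L^*$ always, we obtain $\E L_{\kh}-L^*\ge\theta/4\ge n^{-1/3}/300$ for large $n$.
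\end{proof}

\end{document}
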